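\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Coleman's conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_{\ell}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\G}{\Gamma}
\newcommand{\Gs}{\widetilde{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\kM}{\mathfrak{M}}
\newcommand{\kN}{\mathfrak{N}}
\newcommand{\kS}{\mathfrak{S}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ksl}{\mathfrak{sl}}
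\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Uniform open image for K3 surfaces]{Coleman's conjecture and uniform open image for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a K3 surface over a number field $k$. The image of the Galois representation on the transcendental lattice of $X$ is commensurable with the group of $\Zh$-points of the Mumford--Tate group. The analogue for K3 surfaces of Serre's uniformity question is whether the index is bounded in terms of $[k:\QQ]$ alone. We prove that such a bound follows from Coleman's conjecture on endomorphism rings of abelian varieties, with no restriction on the polarization, the Picard number or the Hodge endomorphisms of $X$. We also prove, unconditionally, that K3 surfaces have no exceptional images at large primes: if $\ell$ exceeds a bound depending only on $[k:\QQ]$, then either the representation modulo $\ell$ becomes reducible over an extension of bounded degree, or its image contains the derived subgroup of the orthogonal group. The main tool is a Hodge--Tate grading modulo $\ell$, which is available whatever the reduction of $X$ at $\ell$.
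\end{abstract}

\maketitle

\section{Introduction}

The transcendental lattice $T=T(X)$ of a K3 surface $X$ over a number field $k\subset\CC$ is the orthogonal complement of the N\'eron--Severi group in $H^{2}(X_{\CC},\ZZ(1))$. It carries a Hodge structure, with Mumford--Tate group $G$, and a Galois representation
\[
\rho:\G_{k}=\Gal(\Qb/k)\to O(T\otimes\Zh).
\]
Let $G(\Zh)$ be the group of adelic points of $G$ that preserve $T\otimes\Zh$. Tankeev \cite{Tan} and Andr\'e \cite{And} proved the Mumford--Tate conjecture for $X$. Cadoret and Moonen \cite[Theorem 6.6]{CM} deduced that the index
\[
i(X)=[G(\Zh):G(\Zh)\cap\rho(\G_{k})]
\]
is finite. This is the analogue of Serre's open image theorem for elliptic curves \cite{Se72}.

Our subject is the uniformity problem: is $i(X)$ bounded in terms of the degree of $k$? For the Kummer surface of the square of an elliptic curve, this contains Serre's uniformity question. We reduce the problem, for all K3 surfaces, to the following conjecture, in which no Galois image appears (see \cite{OSZ}).

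\begin{conj}
For given $g$ and $d$, the rings $\End(A_{\Qb})$, where $A$ is an abelian variety of dimension $g$ over a number field of degree $d$, fall into finitely many isomorphism classes.
\end{conj}

\begin{thm}\label{thm:main}
Assume Coleman's conjecture. For every $d$ there is a constant $C(d)$ such that $i(X)\leq C(d)$ for every K3 surface $X$ over a number field of degree at most $d$. Moreover, the pairs $(T,G)$ attached to these surfaces fall into finitely many isomorphism classes.
\end{thm}

Theorem \ref{thm:main} is proved in Section \ref{sec:index}. It is an implication: we do not prove Coleman's conjecture, and we obtain no unconditional bound for $i(X)$.

Through the Kuga--Satake construction, Coleman's conjecture controls the algebra spanned by the Galois group in the spin representation. That algebra does not determine the group. When $T$ has rank $5$, for example, the irreducible subgroup $SO_{3}$ of $SO_{5}$ gives the same algebra as $SO_{5}$. Such subgroups are usually excluded with the tame inertia at $\ell$. This does not suffice for a uniform bound, because $\ell$ may ramify in $k$ and $X$ may have bad reduction at $\ell$; the tame inertia can then act on $T/\ell T$ through a very small group. We replace it by a grading that comes from Breuil--Kisin modules. This gives the following unconditional result, proved in Section \ref{sec:modl}.

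\begin{thm}\label{thm:uncond}
There is an absolute constant $m$, and for every $d$ a constant $\ell_{0}(d)$, with the following property. Let $X$ be a K3 surface over a number field $k$ of degree at most $d$, and let $\ell\geq\ell_{0}(d)$ be a prime. Then one of the following holds:

i) the space $T\otimes\Fb$ is reducible under an open subgroup of $\G_{k}$ of index at most $m$;

ii) the prime $\ell$ does not divide $\disc T$, and the image of $\G_{k}$ in $O(T/\ell T)$ contains the derived subgroup $\Omega(T/\ell T)$.
\end{thm}

For instance, when $\ell$ is large the image is never $PSL_{2}(\FF_{\ell})$ acting irreducibly in dimension at least $5$, nor $G_{2}(\FF_{\ell})$ acting in dimension $7$. Applying our results to Kummer surfaces, we get:

\begin{cor}\label{cor:surf}
Assume Coleman's conjecture. Let $B$ be an abelian surface with $\End(B_{\Qb})=\ZZ$ over a number field of degree at most $d$. For every prime $\ell$ larger than a constant depending only on $d$, the image of the Galois action on $B[\ell]$ contains $Sp_{4}(\FF_{\ell})$.
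\end{cor}

The closest earlier work is by Orr, Skorobogatov and Zarhin \cite{OSZ}. They show that Coleman's conjecture implies the finiteness of the set of N\'eron--Severi lattices, and the boundedness of the Brauer groups, of K3 surfaces over number fields of bounded degree. Their bound for Brauer groups concerns the vectors fixed by $\rho$ modulo $n$, whereas Theorem \ref{thm:main} describes the whole image. R\'emond \cite{Rem} had derived from the same conjecture uniform bounds for torsion and isogenies of abelian varieties.

For a fixed prime and a one-parameter family, a uniform open image theorem is known unconditionally by Cadoret and Tamagawa \cite{CT}; see also \cite{CC}. For elliptic curves, the preprint \cite{BL} deduces uniformity from a form of the Bombieri--Lang conjecture. For abelian surfaces, Dieulefait \cite{Die} and Lombardo \cite{Lom} exclude the subgroup $SO_{3}$ under hypotheses on the reduction at $\ell$.

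Here is the plan of the paper. Section 2 recalls the Mumford--Tate group and the Kuga--Satake variety of $X$, and gives two criteria for a Lie subalgebra to be large. In Section 3 we construct the grading modulo $\ell$ and prove Theorem \ref{thm:uncond}. Coleman's conjecture enters in Section 4, where it bounds the algebra spanned by the Galois group and reduces the problem to one family of surfaces. In Section 5 we treat the large primes, then a fixed prime, and finally the adelic image.

\section{Hodge theory: Mumford--Tate group, Kuga--Satake variety}

\subsection{Notations, conventions}

Number fields are subfields of $\Qb\subset\CC$. The rank of $T$ is denoted by $r$, so that $2\leq r\leq21$. For an integral Hodge structure $V$ of weight $0$, we write $\Hdg(V)$ for its lattice of Hodge classes. By the Hodge--Riemann relations, each lattice $\Hdg(\wedge^{i}T)$ is definite.

A graded vector space is \emph{of K3 type} if its parts of degrees $1$ and $-1$ are lines and the rest has degree $0$. We use the same words for a Hodge--Tate representation with these weights.

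Let $C(T)$ be the Clifford algebra. Over a ring in which $2\disc T$ is invertible, we identify $C(T)$ with $\wedge^{\bullet}T$, and $\wedge^{2}T$ with $\so(T)$, in such a way that $\so(T)$ acts on $C(T)$ by commutators.

For a subgroup $\G$ of $GL_{r}(\FF_{\ell})$, we denote by $\G^{+}$ the subgroup generated by the elements of order $\ell$.

\subsection{The Mumford--Tate group of $X$}\label{subsec:MT}

By Zarhin \cite{Zar}, the algebra $E$ of Hodge endomorphisms of $T_{\QQ}$ is a totally real field or a CM field, and $G$ is the neutral component of the group of $E$-linear isometries. Let $E_{0}$ be the maximal totally real subfield of $E$. We denote by
\[
\pi:\Gs\to G
\]
the simply connected cover of the derived group $G^{\mathrm{der}}$. We put $\Gs(\ZZ_{\ell})=\pi^{-1}(G(\ZZ_{\ell}))$ and $\Gs(\Zh)=\prod_{\ell}\Gs(\ZZ_{\ell})$.

Let $F$ be an algebraically closed field, of characteristic $0$ or of characteristic large in terms of $(T,G)$. Then $T_{F}$ is the direct sum of the eigenspaces $T_{\sigma}$ of the order $E\cap\End(T)$. There are two cases:

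a) If $E$ is totally real, the $T_{\sigma}$ are pairwise orthogonal, of dimension at least $3$ (see \cite{vG}), and $G_{F}=\prod_{\sigma}SO(T_{\sigma})$. We put $\ks_{\sigma}=\so(T_{\sigma})$.

b) If $E$ is a CM field, $T_{\bar{\sigma}}$ is dual to $T_{\sigma}$, and $G_{F}=\prod_{\sigma}GL(T_{\sigma})$, with one factor for each pair $\{\sigma,\bar{\sigma}\}$. We put $\ks_{\sigma}=\ksl(T_{\sigma})$.

In both cases the factors are indexed by the embeddings of $E_{0}$, and the Lie algebra of $G_{F}^{\mathrm{der}}$ is $\ks=\bigoplus\ks_{\sigma}$.

\begin{lem}\label{lem:stab}
The group $G$ is the subgroup of $O(T_{\QQ})$ that fixes $\Hdg(\wedge^{\bullet}T)$ pointwise.
\end{lem}

\begin{proof}
Take $F=\CC$. The Hodge classes span the $G$-invariants. In case a), the top exterior power of each $T_{\sigma}$ consists of invariants, and an isometry fixing them lies in $\prod SO(T_{\sigma})$. In case b), consider the element of $\wedge^{2}T_{F}=\so(T_{F})$ which is $1$ on $T_{\sigma}$, $-1$ on $T_{\bar{\sigma}}$ and $0$ elsewhere. It is invariant, and an isometry commuting with all these elements lies in $\prod GL(T_{\sigma})$.
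\end{proof}

\subsection{Two criteria for a Lie subalgebra to be large}

\begin{lem}\label{lem:inv}
Let $\G\subset G(F)$ be a subgroup acting semisimply on $T_{F}$. Suppose that every element of $\wedge^{\bullet}T_{F}$ fixed by a subgroup of index at most $2$ of $\G$ is killed by $\ks$. Then:

i) each $T_{\sigma}$ is irreducible under $\G$;

ii) a $\G$-stable Lie subalgebra $\kn\subset\ks$ that maps onto each $\ks_{\sigma}$ is equal to $\ks$.
\end{lem}

\begin{proof}
i) Suppose that $p\neq0,1$ is a $\G$-equivariant idempotent of $T_{\sigma}$. In case b), it is a $\G$-invariant element of $T_{\sigma}\otimes T_{\bar{\sigma}}\subset\wedge^{2}T_{F}$ which is not killed by $\ks_{\sigma}$, a contradiction.

In case a), let $p^{\dagger}$ be the adjoint of $p$. The invariant $p-p^{\dagger}\in\so(T_{\sigma})$ is central, hence zero. So the image $U$ of $p$ is non-degenerate, and a subgroup of index at most $2$ fixes its top exterior power. Then $U$ is stable under $\so(T_{\sigma})$, which is impossible since $\dim T_{\sigma}\geq3$.

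ii) Write $\ks$ as a sum of simple ideals. If $\kn\neq\ks$, then by Ribet's form of Goursat's lemma \cite{Rib} there are two of them, $\mathfrak{a}$ and $\mathfrak{b}$, such that the image of $\kn$ in $\mathfrak{a}\oplus\mathfrak{b}$ is the graph of an isomorphism. They lie in different factors $\ks_{\sigma}$, so the exterior product embeds $\mathfrak{a}\otimes\mathfrak{b}$ in $\wedge^{4}T_{F}$. The isomorphism is $\G$-equivariant. By means of the trace form, it gives a non-zero $\G$-invariant in $\mathfrak{a}\otimes\mathfrak{b}$. This invariant is not killed by $\mathfrak{a}$, a contradiction.
\end{proof}

In characteristic $0$, the next lemma is the classical argument behind the results of \cite{Zar} and \cite{Tan}.

\begin{lem}\label{lem:graded}
Let $U$ be a graded vector space over an algebraically closed field of characteristic different from $2$. Let $\kn\subset\End(U)$ be a graded Lie subalgebra acting irreducibly.

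a) Suppose that $U$ is of K3 type, that $\dim U\geq3$, and that $\kn\subset\so(U)$ for a non-degenerate symmetric form of degree $0$. Then $\kn=\so(U)$.

b) Suppose that $U=U_{1}\oplus U_{0}$ with $\dim U_{1}=1$. Then $\kn\supset\ksl(U)$.
\end{lem}

\begin{proof}
Let $\mathfrak{g}$ be $\so(U)$ in case a) and $\mathfrak{gl}(U)$ in case b). Its degrees are $-1,0,1$. Let $x$ span $U_{1}$. This line is stable under $\kn_{0}\oplus\kn_{1}$. By irreducibility and the Poincar\'e--Birkhoff--Witt theorem, $x$ therefore generates $U$ under $\kn_{-1}$, and so $\kn_{-1}x=U_{0}$. Evaluation at $x$ is a bijection $\mathfrak{g}_{-1}\to U_{0}$, hence $\kn_{-1}=\mathfrak{g}_{-1}$. The same argument in the dual space gives $\kn_{1}=\mathfrak{g}_{1}$. These two spaces generate $\so(U)$, respectively $\ksl(U)$.
\end{proof}

\subsection{The Kuga--Satake variety}\label{subsec:KS}

Let $H=C(T)$, with the Kuga--Satake Hodge structure. We say that $X/k$ is \emph{prepared} if $\G_{k}$ acts trivially on $\NS(X_{\Qb})$ and there is an abelian variety $A/k$ such that:
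\begin{itemize}
\item $H_{1}(A_{\CC},\ZZ)=H$ as Hodge structures;
\item $\G_{k}$ acts on $H\otimes\Zh$ by left multiplication, through a lift $\tilde{\rho}$ of $\rho$ to $GSpin(T)$;
\item $A$ is semistable and all its endomorphisms are defined over $k$.
\end{itemize}
These properties persist over finite extensions. We recall the following result.

\begin{thm}[\cite{Riz}, \cite{MP}, {\cite[Section 5]{OSZ}}]\label{thm:KS}
There is an absolute constant $d_{0}$ such that every K3 surface over a number field becomes prepared over an extension of degree at most $d_{0}$.
\end{thm}

\begin{rem}
In \cite{OSZ}, the independence from the polarization is obtained by using the Clifford algebra of one fixed unimodular lattice containing $T$. Once the Galois action on $\NS(X_{\Qb})$ has been made trivial, $\tilde{\rho}$ takes its values in $GSpin(T)$, and our $A$ is the abelian subvariety with lattice $C(T)$. The third condition holds after adjoining $A[15]$.
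\end{rem}

Let $X/k$ be prepared. Left multiplication embeds $C(T)$ in $\End(H)$, compatibly with the Hodge structures and with the Galois actions. The Hodge classes of $C(T)$ are thus endomorphisms of $A$, and Lemma \ref{lem:stab} gives
\[
\rho(\G_{k})\subset G(\Zh).
\]
The trace form of $\End(H)$ restricts on $\wedge^{i}T_{\QQ}$ to $\pm2^{r}$ times the natural form. In particular, if $\ell\nmid2\disc T$, the Galois module $T\otimes\ZZ_{\ell}$ is a direct summand of $\End(H\otimes\ZZ_{\ell})$.

Write $T\otimes\QQ_{\ell}=\bigoplus_{\lambda}T_{\lambda}$, where $\lambda$ runs over the places of $E_{0}$ above $\ell$.

\begin{lem}\label{lem:HT}
Let $X/k$ be prepared. For each $\lambda$ there is a place $v\mid\ell$ of $k$ at which $T_{\lambda}$ is of K3 type and the other summands have only the Hodge--Tate weight $0$.
\end{lem}

\begin{proof}
The projector $\End(H_{\QQ})\to T_{\QQ}$ and the elements of $E_{0}$ are Hodge tensors on $A$. By the theorems of Deligne and of Blasius--Wintenberger (\cite{Bla}, \cite[Section 5.6]{Moo}), such tensors have de Rham components over $\Qb$. These correspond to the \'etale components under the comparison isomorphism attached to any embedding $j:\Qb\to\Qb_{\ell}$.

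On the two graded pieces of non-zero degree of the de Rham realization of $T$, the field $E_{0}$ acts through one embedding $\sigma_{0}:E_{0}\to\Qb$. Choose $j$ such that $j\circ\sigma_{0}$ induces $\lambda$, and let $v$ be the place induced by $j$.
\end{proof}

\section{Galois images modulo $\ell$}\label{sec:modl}

No conjecture is assumed in this section.

\subsection{A Hodge--Tate grading modulo $\ell$}

Let $K$ be a finite extension of $\QQ_{\ell}$ with ramification index $e$, and let $A/K$ be a semistable abelian variety. Let $W$ be a direct summand of the $\ZZ_{\ell}[\G_{K}]$-module $\End(T_{\ell}A)$, and put $\overline{W}=W\otimes\Fb$. For $N\geq1$, let $\mathcal{C}_{N}$ be the category of direct summands of finite sums of the $\G_{K}$-modules
\[
\overline{W}^{\otimes a}\otimes(\overline{W}^{\vee})^{\otimes b},\qquad a+b\leq N.
\]

\begin{prop}\label{prop:grading}
Suppose that $\ell-1>4Ne$. There is an $\Fb$-linear functor $U\mapsto U^{\gr}$ from $\mathcal{C}_{N}$ to graded vector spaces such that:

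i) it preserves dimensions, and it is compatible with tensor products, symmetries and duals, as long as the tensors have length at most $N$;

ii) the degrees of $\overline{W}^{\gr}$, with their multiplicities, are the Hodge--Tate weights of $W$ (for one of the two sign conventions).
\end{prop}

\begin{rem}
The estimate of valuations in the proof is the one behind the full faithfulness theorems of Raynaud \cite{Ray} and Caruso \cite{Car} for small ramification.
\end{rem}

\begin{proof}
(Of Proposition \ref{prop:grading}). Let $\kappa\subset\Fb$ be the residue field of $K$. Let $\kS$ be the ring of power series in $u$ over the Witt vectors of $\kappa$, with $\varphi(u)=u^{\ell}$. Let $\xi\in\kS$ be the Eisenstein polynomial of a uniformizer, so that $\kS/\xi=\mathcal{O}_{K}$ and $\xi\equiv u^{e}\bmod\ell$. Let $K_{\infty}$ be generated by a compatible system of $\ell$-power roots of that uniformizer.

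We use the following results of Kisin \cite[Sections 1.2, 1.3 and 2.1]{Kis}. A stable lattice in an effective semistable representation corresponds to a finite free $\kS$-module $\kM$ with an injective map $\Phi:\varphi^{*}\kM\to\kM$, whose cokernel is killed by a power of $\xi$. The elementary divisors of $\Phi$ at $\xi$ are given by the Hodge--Tate weights. The functor from such modules to representations of $\G_{K_{\infty}}$ is fully faithful and respects tensor products. Finally, $(\kM/\ell)[1/u]$ is the \'etale $\varphi$-module attached by Fontaine to the reduction of the lattice modulo $\ell$.

Let $\kM$ correspond to $H^{1}(A_{\overline{K}},\ZZ_{\ell})$, and let $\kM'$ be the image of $\Phi$. The quotient $\kM/\kM'$ is killed by $\xi$ and has projective dimension $1$ over $\kS$, so it is free over $\mathcal{O}_{K}$. We can therefore choose a grading such that
\[
\kM=\kM_{0}\oplus\kM_{1},\qquad\kM'=\kM_{0}\oplus\xi\kM_{1}.
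\]
Put $M=\kM/\ell$, $M'=M_{0}\oplus u^{e}M_{1}$ and $V=H^{1}(A_{\overline{K}},\FF_{\ell})$. We write $M^{a,b}=M^{\otimes a}\otimes(M^{\vee})^{\otimes b}$, and similarly for $M'$ and $V$. The module $M^{a,b}$ is graded, and
\begin{equation}\label{eq:lattice}
(M')^{a,b}=\bigoplus_{i}u^{ei}M_{i}^{a,b},\qquad|i|\leq a+b.
\end{equation}

Let $t\neq0$ be a $\G_{K}$-invariant element of $V^{a,b}$, with $a+b\leq4N$. It corresponds to an element of $M^{a,b}[1/u]$, still denoted by $t$, such that $t=\Phi(1\otimes t)$. If $t$ has valuation $n$ with respect to the lattice $M^{a,b}$, this equation shows that it has valuation $\ell n$ with respect to $(M')^{a,b}$. By \eqref{eq:lattice},
\[
(\ell-1)|n|\leq4Ne<\ell-1,
\]
so $n=0$. Thus $t$ lies in both lattices, and its reduction modulo $u$ has only components of degree $\leq0$. Let $t^{\gr}$ be its component of degree $0$.

Taking the component of degree $0$ of tensors of degree $\leq0$ commutes with products, permutations and contractions. We extend $t\mapsto t^{\gr}$ linearly over $\Fb$. This gives a functor on the spaces $V^{a,b}\otimes\Fb$ with $a+b\leq2N$, which sends $V\otimes\Fb$ to $(M/uM)\otimes_{\kappa}\Fb$. It extends to direct sums and to images of idempotents, hence to $\mathcal{C}_{N}$.

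An idempotent keeps its rank at each step. Indeed, $V$ and $M$ become isomorphic over a separable closure of $\kappa((u))$, compatibly with the invariant tensors. An idempotent over $\Fb[[u]]$ has constant rank. An idempotent of a filtered space has the same rank as its associated graded map. This proves i).

For ii), put $\kN=\kM\otimes\kM^{\vee}$ and $\kN'=\bigoplus\xi^{i}\kN_{i}$. By full faithfulness, the projector onto $W$ comes from an idempotent $\varepsilon$ of $\kN$ commuting with Frobenius. Up to a Tate twist, $\varepsilon\kN$ is the module attached to $W$. Since $\varepsilon$ preserves $\kN$ and $\kN'$, it preserves the filtration of $\kN/\xi\kN$ by the images of $\kN\cap\xi^{-i}\kN'$. It thus induces an idempotent on each graded piece $\kN_{i}/\xi\kN_{i}$, which is a free $\mathcal{O}_{K}$-module.

Computed over $K$, the rank of this idempotent is the multiplicity of $\xi^{i}$ among the elementary divisors of $\varepsilon\kN'$ relative to $\varepsilon\kN$. Computed over $\kappa$, it is the dimension of the part of degree $i$ of $\overline{W}^{\gr}$. The two numbers are equal, which proves ii).
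\end{proof}

\subsection{The subgroup generated by the elements of order $\ell$}\label{subsec:Nori}

Let $\ell$ be larger than an absolute constant, and let $\overline{\G}\subset GL_{r}(\FF_{\ell})$ act semisimply, with $r\leq21$. We need three known results.

First, by Serre \cite{Se94}, a tensor product of $N$ semisimple representations of dimension at most $r$ is semisimple if $\ell>N(r-1)$.

Second, by Larsen and Pink \cite[Theorem 0.2]{LP}, there are normal subgroups $\G_{3}\subset\G_{2}\subset\G_{1}$ of $\overline{\G}$ with the following properties. The index of $\G_{1}$ is at most an absolute constant $J$. The quotient $\G_{1}/\G_{2}$ is a product of simple groups of Lie type in characteristic $\ell$. The quotient $\G_{2}/\G_{3}$ is abelian of order prime to $\ell$, and $\G_{3}$ is an $\ell$-group.

Here $\G_{3}$ is trivial, by semisimplicity. An element of order $\ell$ lies in $\G_{1}$, and it preserves each of the at most $r$ weight spaces of $\G_{2}$. Therefore
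\begin{equation}\label{eq:LP}
\G_{1}=\G_{2}\cdot\overline{\G}^{+},\qquad\G_{2}\text{ central in }\G_{1}.
\end{equation}

Third, let $\mathbf{N}$ be the algebraic group generated by the one-parameter groups $\exp(t\log\gamma)$, for $\gamma\in\overline{\G}$ of order $\ell$. By Nori \cite[Theorem B]{Nor}, one has $\overline{\G}^{+}=\mathbf{N}(\FF_{\ell})^{+}$. We denote by $\kn$ the Lie algebra over $\Fb$ generated by the elements $\log\gamma$. It is defined over $\FF_{\ell}$, stable under $\overline{\G}$, and contained in the Lie algebra of $\mathbf{N}$.

Now let $X/k$ be prepared, with $[k:\QQ]\leq d$, and let $\ell\nmid\disc T$ be large in terms of $d$. Suppose that the image $\overline{\G}$ of $\G_{k}$ acts semisimply on $T/\ell T$. Let $W$ be a direct summand of the Galois module $T\otimes\ZZ_{\ell}$, and let $v\mid\ell$ be a place of $k$. By Section \ref{subsec:KS}, Proposition \ref{prop:grading} applies to $W$ over $k_{v}$, with $N=2r^{2}$.

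\begin{prop}\label{prop:big}
Let $U\subset\overline{W}$ be a $\G_{k}$-stable subspace which is irreducible under $\G_{1}$, and let $\kn_{U}$ be the image of $\kn$ in $\End(U)$.

a) If $U$ is non-degenerate of dimension at least $3$ and $U^{\gr}$ is of K3 type, then $\kn_{U}=\so(U)$.

b) If the degrees of $U^{\gr}$ are $1,0,\dots,0$, then $\kn_{U}=\ksl(U)$.
\end{prop}

\begin{proof}
By \eqref{eq:LP} and Schur's lemma, $U$ is irreducible under $\overline{\G}^{+}$, hence under $\kn_{U}$. By Burnside's theorem, the multiplication map
\[
\bigoplus_{j=0}^{r^{2}}\kn_{U}^{\otimes j}\longrightarrow\End(U)
\]
is onto. By Serre's theorem, all the $\G_{k}$-modules involved are semisimple. So they are objects of $\mathcal{C}_{N}$, and the map has an equivariant section.

Let us apply the functor. Then $\kn_{U}^{\gr}$ is a graded Lie subalgebra of $\End(U^{\gr})$. Since the section is preserved, it generates $\End(U^{\gr})$ as an algebra, and so it acts irreducibly. In case a), the quadratic form and its inverse are also preserved, and $\kn_{U}^{\gr}\subset\so(U^{\gr})$.

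Lemma \ref{lem:graded} now shows that $\dim\kn_{U}=\dim\kn_{U}^{\gr}$ is at least $\dim\so(U)$, respectively $\dim\ksl(U)$. As $\kn_{U}$ is contained in $\so(U)$, respectively in $\ksl(U)$, equality holds.
\end{proof}

\subsection{There are no exceptional images}

\begin{proof}
(Of Theorem \ref{thm:uncond}). Take $m=2Jd_{0}$ and suppose that i) fails. Replace $k$ by an extension of degree at most $d_{0}$ over which $X$ is prepared. Then $T\otimes\Fb$ is irreducible under every open subgroup of index at most $2J$. In particular $r\geq3$, because $SO_{2}$ is abelian.

The group $\G_{k}$ acts trivially on $\NS(X_{\Qb})$, hence on the discriminant group $T^{\vee}/T$. The $\ell$-torsion of that group embeds in $T/\ell T$, so it vanishes by irreducibility. Thus $\ell\nmid\disc T$.

The representation $W=T\otimes\ZZ_{\ell}$ is of K3 type at each place above $\ell$. By Propositions \ref{prop:grading} and \ref{prop:big}, we have $\kn=\so(T\otimes\Fb)$. Hence $\mathbf{N}$ is the special orthogonal group, and Nori's theorem gives $\overline{\G}^{+}=\Omega(T/\ell T)$.
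\end{proof}

\section{Consequences of Coleman's conjecture}

From now on we assume Coleman's conjecture. All fields have bounded degree, and \emph{bounded} means bounded in terms of that degree.

For an abelian variety $B$, let $\delta(B)\neq0$ be the discriminant of the form $\Tr(xy\,|\,H_{1}(B_{\CC},\ZZ))$ on $\End(B_{\Qb})$. A semisimple $\QQ$-algebra has finitely many modules of a given dimension. Therefore $\delta(B)$ takes finitely many values when the dimension of $B$ and the degree of its field are bounded.

\subsection{The algebra spanned by the Galois group}

Let $X/k$ be prepared, and let $\cM$ be the commutant of $\End(A)$ in $\End(H)$. Since $\End(A)$ consists of the $G$-invariants of $\End(H)$, the ring $\cM$ depends only on $(T,G)$. It is an order in a semisimple algebra, and $\cM_{\QQ}$ contains the Lie algebra of $G$, acting on $H_{\QQ}$ by left multiplication.

The following lemma is essentially contained in \cite{OSZ}; see also \cite{Rem}. We give the short proof.

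\begin{lem}\label{lem:algebra}
For every $d$ there is an integer $c(d)\geq1$ with the following property. If $X/k$ is prepared and $[k:\QQ]\leq d$, then for every $\ell$ the $\ZZ_{\ell}$-span $\Lambda$ of the image of $\G_{k}$ in $\End(H\otimes\ZZ_{\ell})$ satisfies
\[
c(d)\,\cM\otimes\ZZ_{\ell}\subset\Lambda\subset\cM\otimes\ZZ_{\ell}.
\]
\end{lem}

\begin{proof}
By Faltings \cite{Fal}, the representation $V=H\otimes\QQ_{\ell}$ is semisimple and $\Lambda\otimes\QQ=\cM\otimes\QQ_{\ell}$. Under left multiplication, $\Lambda\otimes\QQ$ is a direct summand of $\End(V)\simeq V^{\oplus2^{r}}$. Choose a stable lattice $\Lambda'$ in a stable complement. Then $\Lambda\oplus\Lambda'$ is the Tate module of an abelian variety $B/k$ isogenous to $A^{2^{r}}$, and
\[
\End(B_{\Qb})\otimes\ZZ_{\ell}=\End_{\G_{k}}(\Lambda\oplus\Lambda').
\]
The block $\End_{\G_{k}}(\Lambda)$ consists of the right multiplications by $\Lambda$, and it is an orthogonal direct summand for the trace form. So the discriminant of $\Lambda$ for the regular trace divides $\delta(B)$.

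The order $\cM\otimes\ZZ_{\ell}$ contains $\Lambda$, hence it lies in the dual of $\Lambda$ for the regular trace. This gives $\delta(B)\,\cM\otimes\ZZ_{\ell}\subset\Lambda$. We take for $c(d)$ a common multiple of the possible values of $\delta(B)$.
\end{proof}

\subsection{Reduction to one family of surfaces}

By \cite[Theorem 5.2]{OSZ}, only finitely many lattices $\NS(X_{\Qb})$ occur in bounded degree. The same is then true of the lattices $T$, since their ranks and discriminants are bounded. The ample cone is determined by the N\'eron--Severi lattice up to isometry. So we can choose a primitive ample class $h$ on each surface in such a way that only finitely many pairs $(\NS(X_{\Qb}),h)$ occur. Let $P\subset H^{2}(X_{\CC},\ZZ(1))$ be the orthogonal complement of $h$.

\begin{lem}\label{lem:norm}
Each space $\Hdg(\wedge^{i}P)_{\QQ}$ is spanned by integral Hodge classes of bounded norm.
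\end{lem}

\begin{proof}
We may assume that $X$ is prepared. The lattice $P\cap\NS(X_{\Qb})$ ranges over a finite set, so it suffices to prove the statement for $\wedge^{i}T$.

The orthogonal projector $\End(H_{\QQ})\to\wedge^{i}T_{\QQ}$ is a morphism of Hodge structures, and its denominator depends only on $T$. The intersections of $\End(A)=\Hdg(\End(H))$ with its image and its kernel therefore span a sublattice of bounded index. They are orthogonal and integral, and $\delta(A)$ is bounded. Hence $\Hdg(\wedge^{i}T)$ has bounded discriminant. Being integral and definite, it has a basis of bounded norm.
\end{proof}

\begin{prop}\label{prop:family}
Let $X_{n}/k_{n}$ be a sequence of K3 surfaces over fields of bounded degree. After passing to a subsequence and to extensions of bounded degree, the surfaces are prepared, and their transcendental lattices and Mumford--Tate groups can be identified with one pair $(T,G)$ so that the following holds. Let $\Pi_{n}\subset G(\Zh)$ be the image of $\G_{k_{n}}$. There are a closed subgroup $\Pi$ of $O(T\otimes\Zh)$ and a closed normal subgroup $\Delta$ of $\Pi$ such that:

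i) $\Pi_{n}\subset\Pi$, and $\Pi_{n}\Delta$ has bounded index in $\Pi$;

ii) $\Pi\cap G(\Zh)$ is open in $G(\Zh)$;

iii) a subgroup of finite index of $\Delta$ is contained in $\pi(\Gs(\Zh))$.
\end{prop}

\begin{proof}
We may assume that the surfaces are prepared, that the classes $h$ have the same square, and that the surfaces carry level $3$ structures. They then define points $x_{n}$ of one fine moduli scheme over $\QQ$ (see \cite{Riz}). We may also assume that $\Hdg(\wedge^{\bullet}P)$ has the same rank $s$ for all $n$.

Let $Z$ be minimal among the closed subsets over $\Qb$ that contain $x_{n}$ for infinitely many $n$. It is irreducible. We replace $Z$ by its smooth locus and keep only the $x_{n}$ that lie on it; they are Zariski dense. After a further bounded extension, $Z$ is defined over $k_{1}$ and every $k_{n}$ contains $k_{1}$.

By Cattani, Deligne and Kaplan \cite{CDK}, the locus of integral Hodge classes of bounded norm in the local system $\wedge^{\bullet}P$ is finite over $Z_{\CC}$. So the set of points at which these classes span a space of dimension at least $s$ is Zariski closed. By Lemma \ref{lem:norm} it contains the $x_{n}$, hence it is all of $Z_{\CC}$.

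Let $z$ be a very general point. The Hodge classes at $z$ remain Hodge classes under every parallel transport. Comparing ranks, we see that transport from $z$ to $x_{n}$ is bijective on $\Hdg(\wedge^{\bullet}P)$. It therefore identifies the transcendental lattices and, by Lemma \ref{lem:stab}, the Mumford--Tate groups. Let $(T,G)$ be the pair at $z$, and fix a path from $z$ to each $x_{n}$.

Let $\Pi$ be the image of the \'etale fundamental group of $Z/k_{1}$, and let $\Delta$ be the image of the geometric fundamental group. The homotopy exact sequence shows that $\Pi_{n}\Delta$ has index at most $[k_{n}:k_{1}]$ in $\Pi$. In particular $\Pi=\Pi_{1}\Delta$ preserves $T\otimes\Zh$, and we restrict all these groups to it. This gives i). Assertion ii) holds because $\Pi_{1}$ is open in $G(\Zh)$, by \cite[Theorem 6.6]{CM}.

The group $\Delta$ is the closure of the topological monodromy group. The latter acts on the definite lattices $\Hdg(\wedge^{i}T)$ through a finite group, so it has a subgroup of finite index in $G(\QQ)\cap O(T)$. The real points of the torus $G/G^{\mathrm{der}}$ form a compact group, and an isogeny maps arithmetic groups onto arithmetic groups \cite[\S8]{Bor}. So a smaller subgroup of finite index lies in $\pi(\Gs(\QQ))\cap O(T)$. Its closure lies in the compact group $\pi(\Gs(\Zh))$, which proves iii).
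\end{proof}

\section{The index of the Galois image}\label{sec:index}

We fix a pair $(T,G)$, and we consider prepared surfaces with that pair over fields of degree at most $d$.

\subsection{Large primes}

\begin{prop}\label{prop:large}
If $\ell$ is large in terms of $d$ and $(T,G)$, the image $\overline{\G}$ of $\G_{k}$ in $G(\FF_{\ell})$ contains $\pi(\Gs(\FF_{\ell}))$.
\end{prop}

\begin{proof}
We may assume that $\ell\nmid c(2Jd)$, that $\cM/\ell\cM$ is semisimple, and that $\ks\subset\cM\otimes\Fb$. By Lemma \ref{lem:algebra}, every open subgroup of $\G_{k}$ of index at most $2J$ spans $\cM/\ell\cM$. This has two consequences.

First, $H/\ell H$ is semisimple. By Serre's theorem, so is $T/\ell T\subset\End(H/\ell H)$. We can thus use the notation of Section \ref{subsec:Nori}, and the normal subgroup $\G_{1}$ also acts semisimply.

Second, an element of $\wedge^{\bullet}T\otimes\Fb=C(T)\otimes\Fb$ fixed by such an open subgroup commutes with $\cM$. It is therefore killed by $\ks$.

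So Lemma \ref{lem:inv} applies to $\G_{1}$, and each $T_{\sigma}$ is irreducible under $\G_{1}$. Note also that $\kn\subset\ks$ and $\mathbf{N}\subset G_{\FF_{\ell}}^{\mathrm{der}}$.

Let $\lambda\mid\ell$ be a place of $E_{0}$. Since $\ell$ is large, $W=T_{\lambda}\cap(T\otimes\ZZ_{\ell})$ is a direct summand of the Galois module $T\otimes\ZZ_{\ell}$, and $\overline{W}$ is the sum of the $T_{\sigma}$ with $\sigma$ above $\lambda$. Choose $v$ as in Lemma \ref{lem:HT}. By Proposition \ref{prop:grading}, the space $\overline{W}^{\gr}$ is of K3 type.

Let $\sigma$ be such that $T_{\sigma}^{\gr}$ contains the line of degree $1$. If $E$ is totally real, $T_{\sigma}^{\gr}$ is self-dual, hence of K3 type. If $E$ is a CM field, the line of degree $-1$ lies in the dual space $T_{\bar{\sigma}}^{\gr}$, so the degrees of $T_{\sigma}^{\gr}$ are $1,0,\dots,0$. In both cases, Proposition \ref{prop:big} shows that $\kn$ maps onto $\ks_{\sigma}$.

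The algebra $\kn$ is defined over $\FF_{\ell}$, and Frobenius permutes transitively the factors above $\lambda$. So $\kn$ maps onto all these factors. As $\lambda$ is arbitrary, Lemma \ref{lem:inv} gives $\kn=\ks$. Thus $\mathbf{N}=G_{\FF_{\ell}}^{\mathrm{der}}$, and by Nori's theorem
\[
\overline{\G}^{+}=G^{\mathrm{der}}(\FF_{\ell})^{+}=\pi(\Gs(\FF_{\ell})).\qedhere
\]
\end{proof}

\subsection{A fixed prime}

The commutator map of $G$ lifts to a morphism $G\times G\to\Gs$. For a closed subgroup $S$ of $G(\ZZ_{\ell})$ or of $G(\Zh)$, let $D(S)$ be the closed subgroup of $\Gs(\ZZ_{\ell})$, respectively of $\Gs(\Zh)$, generated by the lifted commutators of elements of $S$. One has $\pi(D(S))\subset S$.

We say that a sequence of closed subgroups of a profinite group converges to a closed subgroup $S$ if, in each finite continuous quotient, its terms eventually have the same image as $S$. In $GL_{n}(\ZZ_{\ell})$, every sequence has a convergent subsequence.

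\begin{prop}\label{prop:fixed}
Let $\ell$ be any prime. Let $X_{n}/k_{n}$ be a sequence of surfaces as above, and let $S_{n}$ be the image of $\G_{k_{n}}$ in $G(\ZZ_{\ell})$. Along a subsequence, $D(S_{n})$ is a constant open subgroup of $\Gs(\ZZ_{\ell})$.
\end{prop}

\begin{proof}
We may assume that the images $R_{n}$ of $\G_{k_{n}}$ in $GL(H\otimes\ZZ_{\ell})$ converge to a group $R$. The groups $S_{n}$ then converge to the image $S$ of $R$ in $G(\ZZ_{\ell})$. Let $\kh$ be the Lie algebra of $S$, tensored with $F=\CC_{\ell}$. We shall prove that $[\kh,\kh]=\ks$.

An open subgroup $R'$ of $R$, of index $j$, is a limit of subgroups of index $j$ of the $R_{n}$. By Lemma \ref{lem:algebra}, the span of $R'$ contains $c(jd)\,\cM\otimes\ZZ_{\ell}$ modulo every power of $\ell$. Hence $R'$ spans $\cM\otimes\QQ_{\ell}$ over $\QQ_{\ell}$.

It follows that $R'$ acts semisimply on $H_{F}$, hence on $T_{F}$, and that its invariants in $C(T)_{F}$ are killed by $\ks$. So Lemma \ref{lem:inv} applies to every open subgroup of $S$. In particular each $T_{\sigma}$ is irreducible under $\kh$.

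Let $\lambda\mid\ell$ be a place of $E_{0}$, and choose places $v_{n}$ of $k_{n}$ as in Lemma \ref{lem:HT}. The field $\QQ_{\ell}$ has finitely many extensions of degree at most $d$, so we may assume that all the completions are one field $K$. The group $\G_{K}$ is topologically finitely generated. So we may also assume that the representations $\G_{K}\to S_{n}$ converge to a representation $\G_{K}\to S$.

These representations form a family over the Banach algebra of continuous functions $\NN\cup\{\infty\}\to\QQ_{\ell}$. By \cite[Sections 4 and 5.1]{BC}, such a family has a Sen operator, which specializes to the Sen operators of its members. The identity $\Theta^{3}=\Theta$ and the characteristic polynomials on the summands of $T\otimes\QQ_{\ell}$ therefore pass to the limit. Thus the Sen operator $\Theta$ of the limit defines a grading of K3 type on $T_{F}$, whose two lines lie in $T_{\lambda}\otimes F$.

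By Sen's theorem \cite{Sen}, the operator $\Theta$ belongs to $\kh$. So $\kh$ is graded, and Lemma \ref{lem:graded} applies to the space $T_{\sigma}$ containing the line of degree $1$. It shows that $[\kh,\kh]$ maps onto $\ks_{\sigma}$. Since $\kh$ is defined over $\QQ_{\ell}$, the same holds for all the factors above $\lambda$. As $\lambda$ is arbitrary, Lemma \ref{lem:inv} gives $[\kh,\kh]=\ks$.

The group $D(S)$ is therefore open in $\Gs(\ZZ_{\ell})$, and the groups $D(S_{n})$ converge to it. The Frattini subgroup of a compact $\ell$-adic Lie group is open. So for large $n$ the group $D(S_{n})$ is contained in $D(S)$ and maps onto its Frattini quotient. Hence $D(S_{n})=D(S)$.
\end{proof}

\subsection{The adelic image}

The passage from each prime to all primes follows Serre's method \cite{Se13}.

\begin{proof}
(Of Theorem \ref{thm:main}). By Proposition \ref{prop:family}, every sequence of surfaces over fields of bounded degree has a subsequence with constant pair $(T,G)$. This proves the second assertion.

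Suppose that the first assertion fails, and take a sequence with $i(X_{n})\to\infty$. Extending the field can only increase the index, so we may assume that we are in the situation of Proposition \ref{prop:family}. Put $D_{n}=D(\Pi_{n})$. We claim that, along a subsequence, $D_{n}$ has bounded index in $\Gs(\Zh)$.

For large $\ell$, the group $\Gs(\FF_{\ell})$ is perfect, and no proper closed subgroup of $\Gs(\ZZ_{\ell})$ maps onto it (see \cite{Vas}). By Proposition \ref{prop:large}, there is thus an integer $\ell_{1}$, independent of $n$, such that $D_{n}$ maps onto $\Gs(\ZZ_{\ell})$ for all $\ell\geq\ell_{1}$.

For such a prime, $D_{n}\cap\Gs(\ZZ_{\ell})$ is normal in $\Gs(\ZZ_{\ell})$. Suppose that it is a proper subgroup. Its image in $\Gs(\FF_{\ell})$ is then proper too, so the quotient maps onto a simple group $Q$ of Lie type in characteristic $\ell$. By Goursat's lemma, $Q$ is a quotient of a closed subgroup of $\prod_{p\neq\ell}\Gs(\ZZ_{p})$. It is therefore a subquotient of $GL_{r}(\FF_{p})$ for some $p\neq\ell$.

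By the theorem of Larsen and Pink, either $|Q|\leq J$, or $Q$ is of Lie type in characteristic $p$. Only finitely many simple groups are of Lie type in two characteristics, and $\ell$ divides $|Q|$. After increasing $\ell_{1}$, this is a contradiction. Hence
\[
D_{n}=D_{n}'\times\prod_{\ell\geq\ell_{1}}\Gs(\ZZ_{\ell}),\qquad D_{n}'\subset\prod_{\ell<\ell_{1}}\Gs(\ZZ_{\ell}).
\]

By Proposition \ref{prop:fixed}, we may assume that the projection of $D_{n}'$ to each factor is a constant open subgroup. Choose an open pro-$\ell$ subgroup $K_{\ell}$ in each factor. The group $D_{n}'\cap\prod K_{\ell}$ has bounded index in $D_{n}'$. It is the product of its projections, because the $K_{\ell}$ are pro-$\ell$ groups for distinct primes. Each of these projections has bounded index in $\Gs(\ZZ_{\ell})$, and the claim follows.

Since $\pi(D_{n})\subset\Pi_{n}$, the claim and assertion iii) of Proposition \ref{prop:family} show that
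\[
[\Pi_{n}\Delta:\Pi_{n}]=[\Delta:\Delta\cap\Pi_{n}]
\]
is bounded. By i), the index of $\Pi_{n}$ in $\Pi$ is bounded. By ii), so is its index in $G(\Zh)$. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}
(Of Corollary \ref{cor:surf}). Let $X$ be the Kummer surface of $B$. One has $T(X)=T(B)(2)$, compatibly with the Galois actions. This lattice has rank $5$, and $G=SO(T_{\QQ})$ since the Hodge group of $B$ is $Sp_{4}$.

Only finitely many lattices $T$ occur, so the degree of the primitive polarization of $B$ is bounded. For large $\ell$, the image of the Galois action on $B[\ell]$ thus lies in $GSp_{4}(\FF_{\ell})$, and it acts on $T/\ell T$ through $PGSp_{4}\simeq SO_{5}$. By Theorem \ref{thm:KS} and Proposition \ref{prop:large}, its projective image contains $PSp_{4}(\FF_{\ell})$. Its commutator subgroup is then $Sp_{4}(\FF_{\ell})$.
\end{proof}

\subsection{Concluding remark}

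\subsubsection*{Abelian varieties of higher dimension}

Proposition \ref{prop:grading} and the proof of Lemma \ref{lem:algebra} apply to abelian varieties of any dimension. What is special to K3 surfaces is Lemma \ref{lem:graded}, which uses the equality $h^{2,0}=1$. For an abelian threefold, the subgroup $GL_{2}\otimes SO_{3}$ of $GSp_{6}$ spans the whole matrix algebra and contains a conjugate of the Hodge cocharacter. Our method cannot exclude it, and we do not know whether Coleman's conjecture implies the analogue of Corollary \ref{cor:surf} in dimension $3$.

\begin{thebibliography}{99}

\bibitem{And} Y. Andr\'e, On the Shafarevich and Tate conjectures for hyperk\"ahler varieties, Math. Ann. 305 (1996).

\bibitem{BC} L. Berger, P. Colmez, Familles de repr\'esentations de de Rham et monodromie $p$-adique, Ast\'erisque 319 (2008).

\bibitem{Bla} D. Blasius, A $p$-adic property of Hodge classes on abelian varieties, in: Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994).

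\bibitem{Bor} A. Borel, Introduction aux groupes arithm\'etiques, Hermann, 1969.

\bibitem{CC} A. Cadoret, F. Charles, A remark on uniform boundedness for Brauer groups, Algebr. Geom. 7 (2020); arXiv:1801.07322.

\bibitem{CM} A. Cadoret, B. Moonen, Integral and adelic aspects of the Mumford--Tate conjecture, J. Inst. Math. Jussieu 19 (2020); arXiv:1508.06426.

\bibitem{CT} A. Cadoret, A. Tamagawa, A uniform open image theorem for $\ell$-adic representations II, Duke Math. J. 162 (2013).

\bibitem{Car} X. Caruso, Repr\'esentations semi-stables de torsion dans le cas $er<p-1$, J. reine angew. Math. 594 (2006).

\bibitem{CDK} E. Cattani, P. Deligne, A. Kaplan, On the locus of Hodge classes, J. Amer. Math. Soc. 8 (1995).

\bibitem{Die} L. Dieulefait, Explicit determination of the images of the Galois representations attached to abelian surfaces with $\End(A)=\ZZ$, Experiment. Math. 11 (2002).

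\bibitem{Fal} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, Invent. Math. 73 (1983).

\bibitem{vG} B. van Geemen, Real multiplication on K3 surfaces and Kuga--Satake varieties, Michigan Math. J. 56 (2008).\bibitem{Kis} M. Kisin, Crystalline representations and $F$-crystals, in: Algebraic geometry and number theory, Progr. Math. 253 (2006).

\bibitem{LP} M. Larsen, R. Pink, Finite subgroups of algebraic groups, J. Amer. Math. Soc. 24 (2011).

\bibitem{Lom} D. Lombardo, Explicit surjectivity of Galois representations for abelian surfaces and $GL_{2}$-varieties, J. Algebra 460 (2016).

\bibitem{MP} K. Madapusi Pera, The Tate conjecture for K3 surfaces in odd characteristic, Invent. Math. 201 (2015).

\bibitem{Moo} B. Moonen, Models of Shimura varieties in mixed characteristics, in: Galois representations in arithmetic algebraic geometry, London Math. Soc. Lecture Note Ser. 254 (1998).

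\bibitem{Nor} M. Nori, On subgroups of $GL_{n}(\FF_{p})$, Invent. Math. 88 (1987).

\bibitem{OSZ} M. Orr, A. Skorobogatov, Yu. Zarhin, On uniformity conjectures for abelian varieties and K3 surfaces, Amer. J. Math. 143 (2021); arXiv:1809.01440.

\bibitem{Ray} M. Raynaud, Sch\'emas en groupes de type $(p,\dots,p)$, Bull. Soc. Math. France 102 (1974).

\bibitem{Rem} G. R\'emond, Conjectures uniformes sur les vari\'et\'es ab\'eliennes, Q. J. Math. 69 (2018).

\bibitem{Rib} K. Ribet, Galois action on division points of abelian varieties with real multiplications, Amer. J. Math. 98 (1976).

\bibitem{Riz} J. Rizov, Kuga--Satake abelian varieties of K3 surfaces in mixed characteristic, J. reine angew. Math. 648 (2010).

\bibitem{Sen} S. Sen, Continuous cohomology and $p$-adic Galois representations, Invent. Math. 62 (1980).

\bibitem{Se72} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, Invent. Math. 15 (1972).

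\bibitem{Se94} J.-P. Serre, Sur la semi-simplicit\'e des produits tensoriels de repr\'esentations de groupes, Invent. Math. 116 (1994).

\bibitem{Se13} J.-P. Serre, Un crit\`ere d'ind\'ependance pour une famille de repr\'esentations $\ell$-adiques, Comment. Math. Helv. 88 (2013).

\bibitem{Tan} S. Tankeev, Surfaces of K3 type over number fields and the Mumford--Tate conjecture II, Izv. Math. 59 (1995).

\bibitem{Vas} A. Vasiu, Surjectivity criteria for $p$-adic representations I, Manuscripta Math. 112 (2003).

\bibitem{Zar} Yu. Zarhin, Hodge groups of K3 surfaces, J. reine angew. Math. 341 (1983).

\bibitem{BL} On Serre's uniformity question and the Bombieri--Lang conjecture, preprint (2026), arXiv:2612.13015.

\end{thebibliography}

\end{document}
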